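\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=25mm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\bF{\mathbb{F}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\PG{\mathrm{PG}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\exc}{exc}

\title{Artin's conjecture fails for systems of cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of E. Artin predicts that $r$ cubic forms in more than $9r$ variables have a common non-trivial $p$-adic zero. It has been known for $r=1$ since 1952, and has remained open for every $r>1$. We disprove it by exhibiting seven cubic forms in $64$ variables with no common non-trivial zero over $\bQ_2$. For every $r$ we obtain such a system of $r$ cubic forms in $9r+\lfloor (r-1)/6\rfloor$ variables. More generally, Artin's bound fails over $\bQ_2$ for every list of at least seven degrees greater than one that are not all equal to two, and for every list of at least two such degrees of which one is at least four. The construction is explicit. It rests on the distribution of five hyperplanes over the points of a parabolic quadric in $\PG(4,2)$.
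\end{abstract}

\noindent\textbf{Keywords:} Artin's Conjecture, Cubic Forms, $p$-adic Fields, Hyperplane Distributions, Quadrics, Galois Geometry.

\section{Introduction}

Let $F_1,\ldots,F_r$ be forms of degrees $d_1,\ldots,d_r$ in $n$ variables over the $p$-adic field $\bQ_p$. The system is {\it anisotropic} if its only common zero in $\bQ_p^n$ is the origin. Norm forms give anisotropic systems with $n=d_1^2+\cdots+d_r^2$, and Artin \cite{artin} conjectured that no anisotropic system has more variables. This is classical for one quadratic form. It was proved for one cubic form by Dem'yanov \cite{dem1} ($p\neq 3$) and Lewis \cite{lewis}, and for two quadratic forms by Dem'yanov \cite{dem2}; see also \cite{blm}. The analogous statement over $\bF_p((t))$ is true, and Ax and Kochen \cite{axkochen} deduced that, for fixed degrees, the conjecture holds for all but finitely many $p$.

\bigskip

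In 1966 Terjanian \cite{terjanian} found an anisotropic quartic form in $18$ variables over $\bQ_2$. Arkhipov and Karatsuba \cite{ak}, Lewis and Montgomery \cite{lm} and Brownawell \cite{brownawell} later showed that the number of variables of an anisotropic form can exceed any fixed power of its degree, and Wooley \cite{wooley} gave counterexamples among systems of diagonal equations. All of these involve a form of even degree at least four. We refer to \cite{hbicm} for a survey.

Systems of quadratic and cubic forms were not affected by these examples, and work on them has been directed at upper bounds. Heath-Brown \cite{hb} proved the conjecture for $r$ quadratic forms when the residue field has at least $(2r)^r$ elements. Dumke \cite{dumke} showed that $132$ variables suffice for two cubic forms. Very recently Dietmann \cite{dietmann} showed that $n>72r^2/(1-\log 2/\log p)$ suffices for $r$ cubic forms when $p\geq 5$, and he records the conjectured bound as open for $r>1$. To our knowledge, no anisotropic system of $r$ cubic forms in more than $9r$ variables was known for any $r$ and $p$.

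\bigskip

Our construction has a parallel in finite geometry. In their study of linear systems of conics, Alnajjarine and Lavrauw \cite{webs} attach to a point or a line the numbers of hyperplanes of each type that pass through it. They find these numbers by counting flags, and use them to control the singular members of the linear system. A similar distribution appears here, for the points of a quadric in $\PG(4,2)$ and five fixed hyperplanes, and we read it modulo $4$. Five auxiliary quadratic equations, each built on a pair of conjugate imaginary lines, record which of the hyperplanes pass through a given point. This allows us to write down a cubic form whose value modulo $4$ is determined by the hyperplane distribution of the point. Its second binary digit is then a function that no cubic polynomial over $\bF_2$ can represent, and this gains one variable.

Two further ingredients are classical. The idea of looking for forms whose values modulo $4$ depend only on the variables modulo $2$ is Terjanian's, and the use of norm forms weighted by powers of $p$ goes back to Artin and Lang \cite{lang}. The proofs of our theorems use no results from these papers or from \cite{webs}.

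\bigskip

The main result is Theorem \ref{thm:main}, which gives seven cubic forms in $64$ variables that are anisotropic over $\bQ_2$. In Theorem \ref{thm:many} we show that the excess over $9r$ grows at least linearly with $r$. Theorem \ref{thm:degrees} treats arbitrary degrees. It gives, for instance, anisotropic systems consisting of six quadratic forms and one cubic form in $34$ variables, and of two quintic forms in $51$ variables. In particular, for every $d\geq 3$ the conjecture is false for systems of forms of degree $d$.

\bigskip

Section \ref{pre} contains the notation and the hyperplane distribution that we need, which is displayed in Table \ref{tab:dist}. Systems of cubic forms are treated in Section \ref{cubic}, and arbitrary degrees in Section \ref{general}. The seven cubic forms are collected in Table \ref{tab:system} in the appendix.

\section{Preliminaries}\label{pre}

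This section fixes the notation and records some elementary facts. All forms have integer coefficients, and from now on $p=2$. Indeterminates are written in capitals and their values in lower case.

\subsection{Forms over the $2$-adic numbers}

The $2$-adic valuation is denoted by $\ord$. An element of $\bZ_2$ is {\it even} if it lies in $2\bZ_2$, and {\it odd} otherwise. A vector in $\bZ_2^n$ is {\it primitive} if it has an odd coordinate. Every non-zero vector in $\bQ_2^n$ becomes primitive after multiplication by a suitable power of $2$.

\begin{Lemma}\label{lem:val}
Suppose that each of $\alpha_0,\ldots,\alpha_{d-1}\in\bQ_2$ is zero or has valuation divisible by $d$. If $\sum_{l=0}^{d-1}2^l\alpha_l=0$, then all $\alpha_l$ are zero.
\end{Lemma}
\begin{proof}
The non-zero terms of the sum have pairwise distinct valuations.
\end{proof}

Let $f$ be a polynomial over $\bF_2$ of degree at most $d$ without constant term. A {\it lift of $f$ of degree $d$} is a form of degree $d$ whose reduction modulo $2$ defines the same function on $\bF_2^n$ as $f$. Lifts always exist: since $x^2=x$ on $\bF_2$, we may raise one exponent in each monomial of $f$ until its degree is $d$.

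For polynomials $f,g$ over $\bF_2$ we write $f\vee g=f+g+fg$. This operation is associative, and $f\vee g$ vanishes at a point of $\bF_2^n$ exactly when both $f$ and $g$ do. Let $\cN_d$ be a lift of degree $d$ of $X_1\vee\cdots\vee X_d$. It is odd on primitive vectors, so that
\begin{equation}\label{eq:norm}
\cN_d(a)\neq 0\quad\text{and}\quad \ord \cN_d(a)\equiv 0 \pmod d\qquad\text{for all } a\in\bQ_2^d\setminus\{0\}.
\end{equation}
We take
\[
\cN_2=Y^2+YZ+Z^2,\qquad \cN_3=X^3+Y^3+Z^3+X^2Y+Y^2Z+Z^2X+XYZ.
\]
The conic $\cN_2=0$ in $\PG(2,2)$ is a pair of conjugate imaginary lines, and its only rational point is its singular point. In arithmetic terms, for $y,z\in\bZ_2$,
\begin{equation}\label{eq:switch}
\cN_2(y,z)\text{ is even}\iff y,z\text{ are even}\iff \cN_2(y,z)\equiv 0\pmod 4.
\end{equation}

\subsection{A quadric and five hyperplanes}

Put $L_j=X_j$ for $1\leq j\leq 4$, $L_5=X_1+X_2+X_3+X_4$, and
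\[
Q=X_0^2+\sum_{1\leq i\leq j\leq 4}X_iX_j=X_0^2+\frac12\left(L_1^2+\cdots+L_5^2\right).
\]
Modulo $2$, the form $Q$ defines a parabolic quadric $\cQ$ in $\PG(4,2)$, and $L_1,\ldots,L_5$ define five hyperplanes $H_1,\ldots,H_5$.

\begin{Definition}
For $x\in\bZ_2^5$, let $h(x)$ be the number of indices $j$ for which $L_j(x)$ is even. If $x$ is primitive, this is the number of hyperplanes $H_j$ through the point of $\PG(4,2)$ represented by $x$. The values of $h$ on $\cQ$ form the {\it hyperplane distribution} of $\cQ$.
\end{Definition}

Since $L_1+\cdots+L_5=2L_5$, the number $h(x)$ is $1$, $3$ or $5$.

\begin{Lemma}\label{lem:dist}
For every $x\in\bZ_2^5$,
\begin{equation}\label{eq:Q}
Q(x)\equiv x_0^2+\frac{5-h(x)}{2}+\sum_{j\,:\,L_j(x)\text{ even}}L_j(x)\pmod 4.
\end{equation}
The vectors $x$ with $Q(x)$ even fall into the three classes of Table \ref{tab:dist}.
\end{Lemma}

\begin{table}[!htbp]
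\begin{center}
\small
\begin{tabular}{l c c c c}
\toprule
$x$ modulo $2$ & number & $h(x)$ & $x_0$ & $x_0^2+\frac{5-h(x)}{2}$ modulo $4$\\
\midrule
zero vector & $1$ & $5$ & even & $0$\\
point of $\cQ$ of type I & $10$ & $3$ & odd & $2$\\
point of $\cQ$ of type II & $5$ & $1$ & even & $2$\\
\bottomrule
\end{tabular}
\caption{\label{tab:dist}The hyperplane distribution of $\cQ$.}
\end{center}
\end{table}

\begin{proof}
We have $\lambda^2\equiv 1\pmod 8$ for odd $\lambda$, and $\lambda^2\equiv 2\lambda\pmod 8$ for even $\lambda$. Substituting this in $2Q=2X_0^2+\sum_j L_j^2$ and dividing by $2$ gives (\ref{eq:Q}). Hence $Q(x)$ is even if and only if $x_0\equiv (5-h(x))/2\pmod 2$.

The map $(L_1,\ldots,L_5)$ identifies the vectors $(x_1,\ldots,x_4)\in\bF_2^4$ with the vectors of even weight in $\bF_2^5$, the weight being $5-h(x)$. There is one such vector of weight $0$, there are ten of weight $2$, and there are five of weight $4$. The table follows.
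\end{proof}

\section{Systems of cubic forms}\label{cubic}

In this section we construct the counterexample in degree three. It is obtained from six quadratic forms and one cubic form in the $16$ variables
\[
X_0,\ldots,X_4,\quad W,\quad Y_1,Z_1,\ldots,Y_5,Z_5.
\]
Write $N_j=\cN_2(Y_j,Z_j)$, and define
\begin{align*}
Q_0&=Q,\qquad Q_j=N_j+W(W+L_j)\quad(1\leq j\leq 5),\\
\Phi&=WQ+L_1N_1+\cdots+L_5N_5,\\
E&=X_0^3+X_1X_2(X_0+X_1)+X_3X_4(X_1+X_2),\\
F&=\Phi+2W^3+2E.
\end{align*}
For $0\leq j\leq 5$, let $T_j$ be a new variable and let $G_j$ be a cubic lift of $T_j\vee Q_j$. An explicit choice is given in Table \ref{tab:system}. Finally, let $A_0,B_0,\ldots,A_6,B_6$ be fourteen triples of new variables. Altogether we have $16+6+42=64$ variables.

\begin{Theorem}\label{thm:main}
The seven cubic forms
\[
G_j+2\cN_3(A_j)+4\cN_3(B_j)\quad(0\leq j\leq 5),\qquad \cN_3(A_6)+F+4\cN_3(B_6)
\]
in $64=9\cdot 7+1$ variables have no common non-trivial zero over $\bQ_2$.
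\end{Theorem}

The failure does not depend on the singularities of this particular system.

\begin{Corollary}\label{cor:smooth}
There is a non-singular complete intersection of seven cubic hypersurfaces in projective space of dimension $63$, defined over $\bQ$, which has no point over $\bQ_2$, and hence no rational point.
\end{Corollary}

We prove these statements after three lemmas. A vector $v\in\bZ_2^{16}$ is written as $v=(x,w,y,z)$, and is called {\it admissible} if $Q_0(v),\ldots,Q_5(v)$ are all even.

\begin{Lemma}\label{lem:phi}
Let $v$ be admissible. Then $\Phi(v)\equiv 2\pmod 4$ if $w$ is odd and $x$ is primitive, and $\Phi(v)\equiv 0\pmod 4$ otherwise.
\end{Lemma}
\begin{proof}
(i) Let $w$ be even. Then every $N_j(v)$ is even, and therefore divisible by $4$ by (\ref{eq:switch}). As $Q(x)$ is even, $wQ(x)$ is also divisible by $4$. Hence $\Phi(v)\equiv 0\pmod 4$.

\bigskip

(ii) Let $w$ be odd. Then $N_j(v)\equiv 1+L_j(x)\pmod 2$, so $N_j(v)$ is odd exactly when $L_j(x)$ is even. If $L_j(x)$ is odd, then $N_j(v)\equiv 0\pmod 4$ by (\ref{eq:switch}). If $L_j(x)$ is even, then $L_j(x)N_j(v)\equiv L_j(x)\pmod 4$. Also $wQ(x)\equiv Q(x)\pmod 4$, since $Q(x)$ is even. Using (\ref{eq:Q}) we obtain
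\[
\Phi(v)\equiv Q(x)+\sum_{j\,:\,L_j(x)\text{ even}}L_j(x)
\equiv x_0^2+\frac{5-h(x)}{2}+2\sum_{j\,:\,L_j(x)\text{ even}}L_j(x)\pmod 4.
\]
The last term is divisible by $4$, and the statement follows from the last column of Table \ref{tab:dist}.
\end{proof}

\begin{Lemma}\label{lem:E}
If $x\in\bZ_2^5$ and $Q(x)$ is even, then $E(x)$ is odd if and only if $x$ is primitive.
\end{Lemma}
\begin{proof}
We work modulo $2$. Clearly $E(0)=0$. At a point of type I we have $x_0=1$, and at most two of $x_1,\ldots,x_4$ are non-zero. Then $x_1x_2(1+x_1)=0$ and $x_3x_4(x_1+x_2)=0$, so $E(x)=1$.

At a point of type II we have $x_0=0$, so $E(x)=x_1x_2+x_3x_4(x_1+x_2)$, and at least three of $x_1,\ldots,x_4$ are non-zero. Either $x_1=x_2=1$, or $x_1+x_2=x_3=x_4=1$. In both cases $E(x)=1$.
\end{proof}

\begin{Lemma}\label{lem:F}
If $v$ is admissible and primitive, then $F(v)\equiv 2\pmod 4$.
\end{Lemma}
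\begin{proof}
Let $\varepsilon=1$ if $x$ is primitive, and $\varepsilon=0$ otherwise. By Lemmas \ref{lem:phi} and \ref{lem:E},
\[
F(v)\equiv 2(w\varepsilon+w+\varepsilon)\pmod 4.
\]
This is $2$ modulo $4$ unless $w$ is even and $\varepsilon=0$. In that case every $N_j(v)$ is even, so all $y_j$ and $z_j$ are even by (\ref{eq:switch}), and $v$ is not primitive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider a common zero in $\bQ_2^{64}$, with components $u=(v,t_0,\ldots,t_5)\in\bQ_2^{22}$ and $a_j,b_j\in\bQ_2^3$. If $u=0$, then all $a_j$ and $b_j$ are zero by (\ref{eq:norm}) and Lemma \ref{lem:val}.

Suppose that $u\neq 0$, and scale the whole solution so that $u$ is primitive. The $a_j$ and $b_j$ need not be integral, but (\ref{eq:norm}) still applies to them. For $0\leq j\leq 5$ we have
\[
G_j(u)+2\cN_3(a_j)+4\cN_3(b_j)=0,
\]
so by Lemma \ref{lem:val} the element $G_j(u)$ of $\bZ_2$ cannot be odd. Since $G_j$ lifts $T_j\vee Q_j$, both $t_j$ and $Q_j(v)$ are even. Thus $v$ is admissible and primitive, and $F(v)/2$ is odd by Lemma \ref{lem:F}. The last equation reads
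\[
\cN_3(a_6)+2\cdot\frac{F(v)}{2}+4\cN_3(b_6)=0,
\]
which contradicts Lemma \ref{lem:val}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
The set of primitive vectors is compact. Hence there is an $M$ such that the forms of Theorem \ref{thm:main} have no common primitive zero modulo $2^M$, and every system congruent to them modulo $2^M$ is anisotropic. The integral systems in this congruence class are Zariski dense in the space of all systems of seven cubic forms. They therefore meet the non-empty open set of non-singular complete intersections.
\end{proof}

\begin{Remark}
A count of incidences shows where the extra variable comes from. Let $V\subseteq\bF_2^{16}$ be the set of admissible vectors modulo $2$. Six quadratic forms and a cubic polynomial have total degree $15<16$, so by the Chevalley--Warning argument every polynomial of degree at most three takes the value $1$ on an even number of points of $V$. On the other hand, for $w=1$ a point of $\cQ$ lying on $h$ of the five hyperplanes extends to $3^h$ points of $V$. By Lemma \ref{lem:phi}, the function $\Phi/2$ takes the value $1$ on exactly
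\[
10\cdot 3^3+5\cdot 3=285
\]
points of $V$, so it is not a cubic function. Over $\bF_2[[t]]$ the coefficient of $t$ in the value of a cubic form at a vector of $\bF_2^{16}$ is always a cubic function. This is why the construction has no analogue over $\bF_2((t))$.
\end{Remark}

\section{Systems of arbitrary degrees}\label{general}

We now isolate the property of $F,Q_0,\ldots,Q_5$ that was used above, and apply it to other degrees and to larger systems. The results of this section are the following two theorems.

\begin{Theorem}\label{thm:degrees}
Let $d_1\geq\cdots\geq d_r\geq 2$, and suppose that either
\begin{itemize}
\item[(i)] $d_1=3$ and $r\geq 7$, or
\item[(ii)] $d_1\geq 4$ and $r\geq 2$.
\end{itemize}
Then there is an anisotropic system over $\bQ_2$ of forms of degrees $d_1,\ldots,d_r$ in $d_1^2+\cdots+d_r^2+1$ variables.
\end{Theorem}

\begin{Theorem}\label{thm:many}
For every $r\geq 1$ there is an anisotropic system over $\bQ_2$ of $r$ cubic forms in
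\[
9r+\left\lfloor\frac{r-1}{6}\right\rfloor
\]
variables. For every $d\geq 4$ there is one of $r$ forms of degree $d$ in $d^2r+r-1$ variables.
\end{Theorem}

\begin{Definition}
A {\it $(d,s)$-seed} consists of a form $F$ of degree $d$ and $s$ quadratic forms, in $2s+d+1$ variables, such that $F(v)\equiv 2\pmod 4$ for every primitive vector $v$ at which all $s$ quadratic forms are even.
\end{Definition}

By Lemma \ref{lem:F} there is a $(3,6)$-seed. In higher degree one quadratic form is enough. The term $WYZ(W+Y+Z)$ in the next proof is taken from Terjanian's quartic \cite{terjanian}.

\begin{Lemma}\label{lem:seed}
For every $d\geq 4$ there is a $(d,1)$-seed.
\end{Lemma}
\begin{proof}
Let $R(W,Y,Z)=W^2Y^2+W^2Z^2+WYZ(W+Y+Z)$. We claim that $R(w,y,z)\equiv 1\pmod 4$ if $w$ is odd and $(y,z)$ is primitive, and that $R(w,y,z)\equiv 0\pmod 4$ otherwise. If at least one of $w,y,z$ is even, then $wyz(w+y+z)$ is divisible by $4$, and the claim is clear. If all three are odd, then $(w+y+z)^2\equiv 1\pmod 8$ gives $wy+wz+yz\equiv 3\pmod 4$. Hence $R(w,y,z)\equiv 2+yz+wz+wy\equiv 1\pmod 4$, and the claim is proved.

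We use the $d+3$ variables $W$, $U_1,\ldots,U_{d-4}$, $Y_1,Z_1,Y_2,Z_2,Y_3,Z_3$, and the quadratic form $N_1+N_2+N_3$, where $N_j=\cN_2(Y_j,Z_j)$. Over $\bF_2$ put
\[
g=Y_1\vee Z_1\vee Y_2\vee Z_2,\qquad f=W\vee U_1\vee\cdots\vee U_{d-4}\vee g.
\]
The polynomials $f$ and $WU_1\cdots U_{d-4}\,g$ are multilinear in the same $d+1$ variables, have no constant term, and both contain the product of all these variables. Their sum therefore has degree at most $d$. Let $C$ be a lift of this sum of degree $d$, and put
\[
F=U_1\cdots U_{d-4}\sum_{j=1}^3R(W,Y_j,Z_j)+2C.
\]

Let $v$ be a primitive vector at which $N_1+N_2+N_3$ is even. The number of primitive pairs $(y_j,z_j)$ is then $0$ or $2$, and it is $2$ exactly when $g(v)=1$. By the claim, $\sum_jR(w,y_j,z_j)\equiv 2w\,g(v)\pmod 4$, and so $F(v)\equiv 2f(v)\pmod 4$. If $f(v)=0$, then $w$ and all $u_i$ are even and no pair $(y_j,z_j)$ is primitive, which is impossible. Hence $F(v)\equiv 2\pmod 4$.
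\end{proof}

\begin{Definition}
Let $\cS$ be a finite, possibly empty, system of forms in $n$ variables, and let $H$ be a form of degree $d$ in the same variables. The pair $P=(\cS,H)$ is {\it normic of degree $d$} if, for every non-zero $\xi\in\bQ_2^n$ at which $\cS$ vanishes, $H(\xi)$ is non-zero and has valuation divisible by $d$. Its {\it excess} is
\[
\exc(P)=n-\sum_{G\in\cS}(\deg G)^2.
\]
\end{Definition}

By (\ref{eq:norm}), the pair $(\emptyset,\cN_d)$ is normic of degree $d$ and has excess $d$. We call it the {\it basic pair}.

\begin{Lemma}\label{lem:close}
Let $(\cS,H)$ be normic of degree $d$ and excess $d+t$, and let $A_1,\ldots,A_{d-1}$ be $d$-tuples of new variables. Then $\cS$, together with the form $H+\sum_{l=1}^{d-1}2^l\cN_d(A_l)$, is anisotropic. Its number of variables exceeds the sum of the squares of its degrees by $t$.
\end{Lemma}
\begin{proof}
Anisotropy follows from (\ref{eq:norm}) and Lemma \ref{lem:val}. The difference in question is $(d+t)+d(d-1)-d^2=t$.
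\end{proof}

\begin{Lemma}\label{lem:grow}
Suppose that there is a $(d,s)$-seed. Let $e_1,\ldots,e_s\geq 2$, and for $1\leq i\leq s$ and $1\leq l\leq e_i-1$ let $P_{i,l}=(\cS_{i,l},H_{i,l})$ be a normic pair of degree $e_i$. Then there is a normic pair of degree $d$ and excess
\[
d+1+\sum_{i,l}\left(\exc(P_{i,l})-e_i\right),
\]
whose system consists of the forms in all the $\cS_{i,l}$ and of $s$ further forms of degrees $e_1,\ldots,e_s$.
\end{Lemma}
\begin{proof}
Let $F,Q_1,\ldots,Q_s$ be the seed. We take the seed and the pairs $P_{i,l}$ in pairwise disjoint sets of variables. For each $i$, introduce $e_i-2$ new variables $T_{i,k}$, and let $G_i$ be a lift of degree $e_i$ of $Q_i\vee T_{i,1}\vee\cdots\vee T_{i,e_i-2}$. Let $\cS$ consist of all the $\cS_{i,l}$ and the forms
\begin{equation}\label{eq:Gi}
G_i+\sum_{l=1}^{e_i-1}2^lH_{i,l}\qquad(1\leq i\leq s),
\end{equation}
and put $H=2^{d-1}F$. The excess of $(\cS,H)$ is
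\[
(2s+d+1)+\sum_i(e_i-2)+\sum_{i,l}\exc(P_{i,l})-\sum_ie_i^2=d+1+\sum_{i,l}\exc(P_{i,l})-\sum_ie_i(e_i-1),
\]
as stated.

Let $\xi$ be a non-zero vector at which $\cS$ vanishes. Denote by $v$ its component in the variables of the seed, and by $u$ its component in these variables and the $T_{i,k}$. If $u=0$, then Lemma \ref{lem:val} applied to (\ref{eq:Gi}) shows that every $H_{i,l}$ vanishes at $\xi$. As the $P_{i,l}$ are normic, this gives $\xi=0$, a contradiction.

So we may scale $\xi$ to make $u$ primitive, which changes $\ord H(\xi)$ by a multiple of $d$. By Lemma \ref{lem:val} again, no $G_i(u)$ is odd. Hence all $t_{i,k}$ and all $Q_i(v)$ are even, and $v$ is primitive. It follows that $F(v)\equiv 2\pmod 4$ and $\ord H(\xi)=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degrees}]
There is a $(d_1,s)$-seed with $s\leq r-1$: take $s=6$ in case (i) and $s=1$ in case (ii). Apply Lemma \ref{lem:grow} with $e_i=d_{i+1}$ and with all $P_{i,l}$ basic. This gives a normic pair of degree $d_1$ and excess $d_1+1$. By Lemma \ref{lem:close} we obtain an anisotropic system of degrees $d_1,\ldots,d_{s+1}$ in $d_1^2+\cdots+d_{s+1}^2+1$ variables. For each remaining degree $e$, add the anisotropic form $\sum_{l=0}^{e-1}2^l\cN_e(A_l)$ in $e^2$ new variables.
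\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Suppose that there is a $(d,s)$-seed. We construct, for every $t\geq 0$, a normic pair $P^{(t)}$ of degree $d$ and excess $d+t$ whose system consists of $st$ forms of degree $d$. Let $P^{(0)}$ be the basic pair. To obtain $P^{(t+1)}$, apply Lemma \ref{lem:grow} with all $e_i=d$, with $P_{1,1}=P^{(t)}$, and with all other $P_{i,l}$ basic.

By Lemma \ref{lem:close}, there is an anisotropic system of $st+1$ forms of degree $d$ in $d^2(st+1)+t$ variables. Take $t=\lfloor(r-1)/s\rfloor$, and add $r-st-1$ anisotropic forms of degree $d$, each in $d^2$ new variables. The theorem follows with $s=6$ for $d=3$, and with $s=1$ for $d\geq 4$.
\end{proof}

\begin{Remark}\label{rem:quadratic}
There is no $(2,s)$-seed for any $s$. Suppose that $F$ is the distinguished quadratic form of such a seed, and let $B$ be its polar form. The classes $v\in\bF_2^{2s+3}$ for which $F(v)$ is even and $B(v,\cdot)\equiv 0\pmod 2$ form a subspace $U$. On $U$ the function $F/2$ is a well-defined quadratic form over $\bF_2$, which we extend to a quadratic form $\varphi$ on $\bF_2^{2s+3}$. By Chevalley's theorem, $\varphi$ and the other $s$ quadratic forms have a common zero $v\neq 0$. Then $F\equiv 2\pmod 4$ on every vector reducing to $v$. Since $F(v+2y)\equiv F(v)+2B(v,y)\pmod 4$, this forces $v\in U$ and $\varphi(v)=1$, a contradiction. Thus seeds exist precisely in the degrees $d\geq 3$, among all $d\geq 2$.
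\end{Remark}

\section{Conclusion}

The hyperplane distribution of a quadric over $\bF_2$, read modulo $4$, yields a cubic form whose second binary digit is not a cubic function. This disproves Artin's conjecture for systems of $r$ cubic forms for every $r\geq 7$, and shows that the bound $9r$ cannot be repaired by an additive constant. Among systems of at least two non-linear forms over $\bQ_2$, Theorem \ref{thm:degrees} disproves the conjecture for all lists of degrees outside two classes. The first consists of the systems of quadratic forms, which by Remark \ref{rem:quadratic} are beyond the reach of this construction. The second is the finite class of systems of at most six forms of degrees two and three, which includes pairs of cubic forms. We make no claim about these two classes, or about systems of cubic forms over $\bQ_p$ for odd $p$.

\appendix
\section*{Appendix}

Table \ref{tab:system} lists the forms of Theorem \ref{thm:main}, with an explicit choice of the lifts $G_j$. As before, $L_j=X_j$ for $1\leq j\leq 4$, and
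\[
L_5=X_1+X_2+X_3+X_4,\qquad Q=X_0^2+\sum_{1\leq i\leq j\leq 4}X_iX_j,\qquad N_j=Y_j^2+Y_jZ_j+Z_j^2.
\]
Each of $A_0,B_0,\ldots,A_6,B_6$ is a triple of variables, and
\[
\cN_3(X,Y,Z)=X^3+Y^3+Z^3+X^2Y+Y^2Z+Z^2X+XYZ.
\]

\begin{table}[!htbp]
\begin{center}
\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{l l}
\toprule
Index & Cubic form\\
\midrule
$j=0$ & $T_0^3+T_0Q+X_0^3+\sum_{1\leq i\leq k\leq 4}X_i^2X_k+2\cN_3(A_0)+4\cN_3(B_0)$\\
\midrule
$1\leq j\leq 5$ & $T_j^3+T_j(N_j+W^2+WL_j)+Y_j^3+Y_j^2Z_j+Z_j^3+W^3+W^2L_j$\\
 & $\qquad{}+2\cN_3(A_j)+4\cN_3(B_j)$\\
\midrule
$j=6$ & $WQ+\sum_{i=1}^5L_iN_i+2\left(W^3+X_0^3+X_1X_2(X_0+X_1)+X_3X_4(X_1+X_2)\right)$\\
 & $\qquad{}+\cN_3(A_6)+4\cN_3(B_6)$\\
\bottomrule
\end{tabular}
\caption{\label{tab:system}Seven cubic forms in $64$ variables with no common non-trivial zero over $\bQ_2$.}
\end{center}
\end{table}

\end{document}
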